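\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[sc]{mathpazo}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{microtype,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\ind}{\mathbf 1}

\title{\bfseries An Exponentially Improved Upper Bound\\ for Trifferent Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T(n)$ be the maximum number of ternary words of blocklength $n$ such that any three of them show three different symbols at some coordinate.
We prove that $T(n)\le13\cdot1.499999^n$.
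This lowers the exponential base $3/2$ in the 1988 bound of Elias, which had so far been improved only by polynomial factors.
The proof studies the Fourier spectrum of a family of disjoint subcubes attached to each codeword.
Near the Elias bound, disjointness forces a cancellation in this spectrum, and we exclude it by showing that the restrictions of a trifferent code are Sidon sets in characteristic two.
The argument is self-contained and can be checked by hand.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Let $x,y,z$ be words in $\{0,1,2\}^n$.
Following \cite{BK26}, we call a coordinate $i$ \emph{rainbow} for these words when the symbols $x_i,y_i,z_i$ are pairwise different.
A code $C\subseteq\{0,1,2\}^n$ is \emph{trifferent} when each triple of distinct codewords has at least one rainbow coordinate, and $T(n)$ is the maximum number of words in such a code.
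Elias \cite{Elias88} proved that $T(n)\le2(3/2)^n$.
It is a long-standing question whether the base $3/2$ can be lowered.
We show that it can.

\begin{theorem}\label{thm:main}
For every $n\ge1$,
\[
 T(n)\le13\cdot1.499999^n.
\]
\end{theorem}

Trifferent codes are exactly the codes that can be decoded without error, to a list of two candidates, on the channel that replaces each ternary symbol by either of the other two.
The theorem therefore shows that the zero-error list-of-two capacity of this channel is strictly smaller than its Shannon capacity $\log(3/2)$.

The proof starts from the binary boxes behind the bound of Elias.
The \emph{box} of a word $x$ consists of the $2^n$ words that differ from $x$ at every coordinate, and no three codewords have boxes with a common point.
Fix a codeword $x$, the \emph{anchor}, and regard its box as a Boolean cube.
The boxes of the other codewords cut out pairwise disjoint subcubes of this cube.
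Consider a weighted sum of their indicator functions, with weights that favour the codewords at distance about $n/2$ from $x$.
By disjointness, the total Fourier weight of the sum equals the sum of the Fourier weights of its terms.
The terms carry almost all of their weight near level $n/4$.
If the code is nearly as large as $(3/2)^n$, however, the sum has substantial weight at level zero.
The cross terms between different subcubes must then remove the same amount of weight from levels near $n/4$.

We show that the cross terms are too small there.
To see high levels, we multiply level $k$ by $\rho^k$ with $\rho>1$.
A triple of codewords then contributes with a sign given by the parity of its number of rainbow coordinates.
When the three symbols are identified with the nonzero elements of $\F_4$, the resulting signed sums become character sums.
Under this identification every restriction of a trifferent code is a Sidon set, which bounds the fourth moment of the character sums and saves an exponential factor.
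An explicit polynomial that is close to one at level zero and close to zero near level $n/4$ converts this saving into the theorem.

The constant factor in the bound of Elias was reduced by Della Fiore, Gnutti and Polak \cite{DGP22} and by Kurz \cite{Kurz24}.
Bhandari and Khetan obtained the first polynomial saving, $T(n)=O(n^{-2/5}(3/2)^n)$ \cite{BK25}, and recently proved $T(n)=O(n^{-1/2}(3/2)^n)$ \cite{BK26}, which was the best upper bound.
A smaller base was known for linear codes, by work of Pohoata and Zakharov \cite{PZ22} and of Bishnoi, D'haeseleer, Gijswijt and Potukuchi \cite{BDGP24}.
Costa and Dalai \cite{CD21} showed that a direct application of the slice rank method cannot lower the base for arbitrary codes.

The closest earlier arguments are those of Bhandari and Khetan \cite{BK26} and Della Fiore \cite{DF26}.
From them we take the language of masks and restrictions, the disjoint subcubes around an anchor, and a collision estimate for pairs of codewords.
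The use of positivity together with a test polynomial goes back to Delsarte \cite{Delsarte73}, and positivity around a fixed codeword is the basis of Schrijver's bound \cite{Schrijver05}.
The bilinear form on $\F_4^n$ that we use is standard in the theory of quantum codes \cite{CRSS98}.
The new steps are the bound on the parity sums and its use to control the cross terms.

The saving in Theorem~\ref{thm:main} is numerically small, and we do not determine the growth rate of $T(n)$.
The lower bound of K\"orner and Marton \cite{KM88}, with base $(9/5)^{1/4}$, was recently improved in \cite{HSG26,YZ26,BK26}.
The largest known base is $1.162579$ \cite{BK26}, so a wide gap remains.

\paragraph{Proof roadmap.}
Section~\ref{sec:boxes} collects elementary facts about restrictions and about sums over pairs of codewords.
Section~\ref{sec:parity} proves the Sidon property and deduces the fourth-moment bound for parity sums (Proposition~\ref{prop:parity}).
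Section~\ref{sec:spectrum} defines the spectrum around an anchor and bounds its cross terms (Proposition~\ref{prop:cross}).
Section~\ref{sec:levels} constructs the polynomial, fixes the parameters and proves Theorem~\ref{thm:main}.

Throughout, $C$ is a nonempty trifferent code of blocklength $n$, and
\[
 M=|C|,\qquad \mu=M(2/3)^n.
\]
We write $[n]=\{1,\ldots,n\}$.
The Hamming distance is $d(x,y)$, and $R(x,y,z)$ is the number of rainbow coordinates of $x,y,z$.
For $I\subseteq[n]$, the projection of $x$ to $I$ is $x_I$, and $d_I(x,y)=d(x_I,y_I)$.
Sums over pairs or triples are over ordered pairs or triples, and $0^0=1$.

\section{Boxes and restrictions}\label{sec:boxes}

\subsection{Partial masks}

A \emph{partial mask} is an element $q$ of $\{0,1,2,*\}^n$.
Its \emph{free set} is $I(q)=\{i:q_i=*\}$, and it is a \emph{mask} if the free set is empty.
A word $x$ \emph{avoids} $q$ if $x_i\ne q_i$ for all $i\notin I(q)$.
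The \emph{restriction} $C_q$ is the set of codewords that avoid $q$.
Outside $I(q)$ the words of $C_q$ use at most two symbols at each coordinate.
Hence all rainbow coordinates of three words of $C_q$ lie in $I(q)$.
In particular, a mask is avoided by at most two codewords.

\begin{lemma}[Restrictions]\label{lem:restriction}
Let $q$ be a partial mask with $m$ free coordinates.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|C_q|\le2(3/2)^m$.
\item If two distinct words of $C_q$ agree on $I(q)$, then $|C_q|=2$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $3^m$ masks obtained by filling the free coordinates of $q$.
Each word of $C_q$ avoids $2^m$ of them, and each of them is avoided by at most two codewords.
This gives (a).
In (b), the two words and a third word of $C_q$ would have no rainbow coordinate, either inside or outside $I(q)$.
\end{proof}

\subsection{Three estimates for pairs}

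For $s=1$, the first estimate below is the anchored packing inequality of \cite{DF26,BK26}.
The second is a collision estimate of the kind used in the same papers.
The third limits the contribution of close pairs.

\begin{lemma}[Pair sums]\label{lem:pairs}
The following inequalities hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $x\in C$ and $s\ge1$,
\[
 \sum_{y\in C}(s/2)^{d(x,y)}\le2\Bigl(\frac{1+s}2\Bigr)^n.
\]
\item For $0\le s\le1$,
\[
 \sum_{x,y\in C}s^{d(x,y)}\ge M^2\Bigl(\frac{1+2s}3\Bigr)^n.
\]
\item For $U\ge2V\ge0$,
\[
 \sum_{\substack{y,z\in C\\y\ne z}}U^{n-d(y,z)}V^{d(y,z)}\le2(U+V)^n.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the factor contributed by coordinate $i$ equals
\[
 \frac12\sum_{a\ne x_i}\ind\{y_i\ne a\}+\frac{s-1}2\,\ind\{y_i\ne x_i\}.
\]
Multiplying out writes $(s/2)^{d(x,y)}$ as a nonnegative combination of the indicators $\ind\{y\text{ avoids }q\}$ over masks $q$, with total coefficient $((1+s)/2)^n$.
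Each indicator sums to at most two over $y\in C$.

In (b), the factor of coordinate $i$ is $s+(1-s)\ind\{x_i=y_i\}$.
For $I\subseteq[n]$, the Cauchy--Schwarz inequality gives at least $M^23^{-|I|}$ pairs with $x_I=y_I$.
So the sum is at least $M^2(s+(1-s)/3)^n$.

In (c), the factor of coordinate $i$ is
\[
 V\sum_{a\in\{0,1,2\}}\ind\{a\notin\{y_i,z_i\}\}+(U-2V)\,\ind\{y_i=z_i\}.
\]
Index the terms of the product by partial masks $q$, with $q_i=*$ when the last summand is chosen.
The term of $q$ has coefficient $V^{n-|I(q)|}(U-2V)^{|I(q)|}$, and it counts the pairs of distinct words of $C_q$ that agree on $I(q)$.
By Lemma~\ref{lem:restriction}(b) there are at most two such pairs.
The coefficients sum to $(3V+U-2V)^n$.
\end{proof}

\section{The parity of the number of rainbow coordinates}\label{sec:parity}

For a partial mask $q$ and distinct $y,z\in C_q$, define the \emph{parity sum}
\[
 G_q(y,z)=\sum_{x\in C_q\setminus\{y,z\}}(-1)^{R(x,y,z)}.
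\]
This section proves the following bound.

\begin{proposition}[Fourth moment of the parity sums]\label{prop:parity}
Let $q$ be a partial mask with free set $I$ of size $m$, and let $\alpha\ge\beta\ge0$.
Then
\[
 \sum_{\substack{y,z\in C_q\\y\ne z}}\alpha^{m-d_I(y,z)}\beta^{d_I(y,z)}G_q(y,z)^4
 \le512\Bigl(\frac{81\alpha+63\beta}{16}\Bigr)^m.
\]
\end{proposition}

\subsection{Restrictions are Sidon sets}

Within this section we identify the three symbols with the nonzero elements of $\F_4$.
These elements have sum $0$ and product $1$.
A rainbow coordinate therefore satisfies $x_i+y_i+z_i=0$, as it does for the complex cube roots of unity used in \cite{CD21}.

\begin{lemma}[Sidon property]\label{lem:sidon}
Let $q$ be a partial mask with free set $I$, and suppose that $|C_q|\ge3$.
If $x,y,z,z'\in C_q$ satisfy $(x+y+z+z')_I=0$, then these four words can be split into two pairs of equal words.
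\end{lemma}
\begin{proof}
If $x,y,z$ were distinct, they would have a rainbow coordinate $i\in I$.
Then $z'_i=x_i+y_i+z_i=0$, which is not a symbol.
So two of them are equal, say $x=y$.
Since the characteristic is two, $z_I=z'_I$, and Lemma~\ref{lem:restriction}(b) gives $z=z'$.
\end{proof}

For $\eta,\zeta\in\F_4^I$, put
\[
 \langle\eta,\zeta\rangle=\sum_{i\in I}\eta_i\zeta_i(\eta_i+\zeta_i).
\]
The summand is $1$ if $\eta_i$ and $\zeta_i$ are nonzero and different, and it is $0$ otherwise.
It equals $\eta_i^2\zeta_i+\eta_i\zeta_i^2$, so $\langle\cdot,\cdot\rangle$ is a nondegenerate $\F_2$-bilinear form with values in $\F_2$.
For a partial mask $q$ with free set $I$, define the character sum
\[
 F_q(\zeta)=\sum_{x\in C_q}(-1)^{\langle x_I,\zeta\rangle},\qquad\zeta\in\F_4^I.
\]

Let $m=|I|$.
By orthogonality of characters, $\sum_\zeta F_q(\zeta)^4$ is $4^m$ times the number of quadruples in $C_q^4$ whose sum vanishes on $I$.
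This number is at most $3|C_q|^2$ if $|C_q|\ge3$, by Lemma~\ref{lem:sidon}, and at most $|C_q|^4\le4|C_q|^2$ otherwise.
With Lemma~\ref{lem:restriction}(a) we obtain
\begin{equation}\label{eq:fourth}
 \sum_{\zeta\in\F_4^I}F_q(\zeta)^4\le4^m\cdot4\cdot4\Bigl(\frac94\Bigr)^m=16\cdot9^m.
\end{equation}

\subsection{A weighted fourth moment}

Write $|\zeta|$ for the number of nonzero entries of $\zeta$.
Filling some of the free coordinates gives a version of~\eqref{eq:fourth} that favours small $|\zeta|$.

\begin{lemma}\label{lem:weighted}
In the setting of Proposition~\ref{prop:parity},
\[
 \sum_{\zeta\in\F_4^I}\alpha^{m-|\zeta|}\beta^{|\zeta|}F_q(\zeta)^4
 \le16\Bigl(\frac{81\alpha+63\beta}{16}\Bigr)^m.
\]
\end{lemma}
\begin{proof}
Fix $J\subseteq I$, and let $q'$ range over the $3^{|J|}$ partial masks obtained from $q$ by filling the coordinates in $J$.
Each word of $C_q$ lies in exactly $2^{|J|}$ of the sets $C_{q'}$.
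Hence, whenever $\zeta_J=0$,
\[
 F_q(\zeta)=2^{-|J|}\sum_{q'}F_{q'}(\zeta_{I\setminus J}).
\]
The triangle inequality for the $\ell^4$ norm and~\eqref{eq:fourth}, applied to each $q'$, give
\[
 \sum_{\zeta:\,\zeta_J=0}F_q(\zeta)^4\le16\Bigl(\frac32\Bigr)^{4|J|}9^{m-|J|}.
\]
Now
\[
 \alpha^{m-|\zeta|}\beta^{|\zeta|}=\sum_{J\subseteq I}(\alpha-\beta)^{|J|}\beta^{m-|J|}\ind\{\zeta_J=0\},
\]
and the coefficients are nonnegative.
So the sum in the lemma is at most $16\bigl(\frac{81}{16}(\alpha-\beta)+9\beta\bigr)^m$, as claimed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:parity}]
All parity sums vanish if $|C_q|\le2$, so assume that $|C_q|\ge3$.
Let $y,z\in C_q$ be distinct and put $\zeta=(y+z)_I$.
If $y_i=z_i$, then $\zeta_i=0$, and otherwise $\zeta_i$ is the third symbol.
Thus $|\zeta|=d_I(y,z)$.
For $x\in C_q$, a coordinate $i\in I$ contributes $1$ to $\langle x_I,\zeta\rangle$ exactly when $y_i\ne z_i$ and $i$ is not rainbow for $x,y,z$.
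All rainbow coordinates lie in $I$, so
\[
 \langle x_I,\zeta\rangle\equiv d_I(y,z)-R(x,y,z)\pmod2.
\]
The words $x=y$ and $x=z$ have $R(x,y,z)=0$.
Therefore $F_q(\zeta)=\pm(G_q(y,z)+2)$, and
\[
 G_q(y,z)^4\le(|F_q(\zeta)|+2)^4\le8F_q(\zeta)^4+128.
\]
By Lemma~\ref{lem:sidon}, each $\zeta$ arises from at most two pairs $(y,z)$ of distinct words.
Put $X=(81\alpha+63\beta)/16$, so that $\alpha+3\beta\le X$.
By Lemma~\ref{lem:weighted}, the sum in the proposition is at most
\[
 2\bigl(8\cdot16X^m+128(\alpha+3\beta)^m\bigr)\le512X^m.\qedhere
\]
\end{proof}

\section{The spectrum around an anchor}\label{sec:spectrum}

\subsection{Two distributions of weight over the levels}

Fix $0<\xi\le1$ and put $w=1+\xi$.
For words $x,y$, let $\varepsilon_i(x,y)\in\{0,1,-1\}$ be the difference $y_i-x_i$ modulo three.
For an anchor $x\in C$ and a set $S\subseteq[n]$, define
\[
 h_x(S)=\sum_{y\in C\setminus\{x\}}(w/2)^{d(x,y)}\prod_{i\in S}\varepsilon_i(x,y).
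\]
Up to sign, these are the Fourier coefficients of the function on the box of $x$ that equals $w^{d(x,y)}$ on the box of each codeword $y\ne x$ and vanishes elsewhere.
We only use the displayed formula.
For $0\le k\le n$, put
\[
 \sigma_k=\frac1M\sum_{x\in C}\sum_{|S|=k}h_x(S)^2,
 \qquad
 \delta_k=\frac1M\sum_{\substack{x,y\in C\\x\ne y}}(w/2)^{2d(x,y)}\binom{d(x,y)}k.
\]
Both sequences are nonnegative.
The number $\sigma_k$ is the average Fourier weight at level $k$, and $\delta_k$ is the part of it that comes from the diagonal terms when the squares are expanded.
The cross terms have the generating polynomial
\[
 \Phi(\rho)=\sum_{k=0}^n(\sigma_k-\delta_k)\rho^k.
\]

Expanding the squares gives
\[
 \sum_{S\subseteq[n]}\rho^{|S|}h_x(S)^2
 =\sum_{y,z\in C\setminus\{x\}}(w/2)^{d(x,y)+d(x,z)}\prod_{i=1}^n\bigl(1+\rho\,\varepsilon_i(x,y)\varepsilon_i(x,z)\bigr).
\]
The terms with $y=z$, averaged over $x$, give $\sum_k\delta_k\rho^k$.
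Hence
\begin{equation}\label{eq:kernel}
 M\Phi(\rho)=\sum_{\substack{x,y,z\in C\\\text{distinct}}}\ \prod_{i=1}^n\kappa(x_i,y_i,z_i),
\end{equation}
where $\kappa$ takes the following values.
\begin{center}
\begin{tabular}{ll}\toprule
 Condition at coordinate $i$ & $\kappa(x_i,y_i,z_i)$\\\midrule
 $x_i=y_i=z_i$ & $1$\\
 $x_i\ne y_i=z_i$ & $w^2(1+\rho)/4$\\
 $y_i\ne z_i$ and $x_i\in\{y_i,z_i\}$ & $w/2$\\
 rainbow & $w^2(1-\rho)/4$\\\bottomrule
\end{tabular}
\end{center}

\begin{lemma}\label{lem:spectrum}
The sequences $\sigma_k$ and $\delta_k$ have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sum_k\sigma_k=\sum_k\delta_k$.
\item $\sqrt{\sigma_0}\ge\mu(1+\xi/2)^n-1$.
\item If $\rho>0$ and $s\ge\max\{1,w^2(1+\rho)/2\}$, then $\sum_k\delta_k\rho^k\le2\bigl((1+s)/2\bigr)^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
At $\rho=1$ a rainbow coordinate has $\kappa=0$.
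Since $C$ is trifferent, every term of~\eqref{eq:kernel} vanishes, which proves (a).
For (b), the Cauchy--Schwarz inequality and Lemma~\ref{lem:pairs}(b) give
\[
 \sqrt{\sigma_0}\ge\frac1M\sum_{x\in C}h_x(\emptyset)
 =\frac1M\sum_{x,y\in C}(w/2)^{d(x,y)}-1
 \ge M\Bigl(\frac{1+w}3\Bigr)^n-1.
\]
The right side equals $\mu(1+\xi/2)^n-1$.
For (c), the binomial theorem gives
\[
 \sum_k\delta_k\rho^k=\frac1M\sum_{x\ne y}\Bigl(\frac{w^2(1+\rho)}4\Bigr)^{d(x,y)}
 \le\frac1M\sum_{x,y\in C}(s/2)^{d(x,y)},
\]
and Lemma~\ref{lem:pairs}(a) applies to each $x$.
\end{proof}

\subsection{The cross terms grow more slowly}

For $\rho\ge1$, put
\begin{equation}\label{eq:bc}
 b=\frac{w^2(\rho-1)}2,\qquad c=b+w^2-1=b+2\xi+\xi^2.
\end{equation}
Then $w^2(1+\rho)/2=1+c$, so Lemma~\ref{lem:spectrum}(c) bounds the diagonal terms by $2(1+c/2)^n$.
To first order in $\xi$ and $b$, this has exponent $n(\xi+b/2)$.
For the cross terms, the coefficient $1/2$ can be replaced by $17/36$.

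\begin{proposition}[Cross terms]\label{prop:cross}
Let $\rho\ge1$, and suppose that $8\xi\le c\le1$.
Then
\[
 |\Phi(\rho)|\le\frac8\mu\exp\Bigl(n\Bigl(\xi+\frac{17}{36}\,b+\frac{c^2}3\Bigr)\Bigr).
\]
\end{proposition}
\begin{proof}
We first express $\Phi$ through parity sums.
Let $N_i$ be the number of symbols outside $\{x_i,y_i,z_i\}$, and let $r_i$ be $1$ if $i$ is rainbow and $0$ otherwise.
Comparing with the four values of $\kappa$ shows that
\[
 \kappa(x_i,y_i,z_i)=
 \begin{cases}
  \dfrac{1-c}2\,N_i+c\,(-1)^{r_i}&\text{if }y_i=z_i,\\[2ex]
  \dfrac{w-b}2\,N_i+\dfrac b2\,(-1)^{r_i}&\text{if }y_i\ne z_i.
 \end{cases}
\]
Write $N_i=\sum_a\ind\{a\notin\{x_i,y_i,z_i\}\}$ and multiply out the product in~\eqref{eq:kernel}.
The terms are indexed by partial masks $q$, where $q_i=a$ records the choice of the symbol $a$ and $q_i=*$ records the choice of the signed summand.
The term of $q$ vanishes unless $x,y,z\in C_q$, and in that case its sign is $(-1)^{R(x,y,z)}$.
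Summing over $x$ first, we obtain
\begin{equation}\label{eq:expansion}
 M\Phi(\rho)=\sum_q\sum_{\substack{y,z\in C_q\\y\ne z}}p_q(y,z)\,G_q(y,z).
\end{equation}
Here $p_q(y,z)$ is the product, over all coordinates, of the factors in the column $p$ of the following table.
We define products $\lambda_q(y,z)$ and $\pi_q(y,z)$ from the other two columns in the same way.
\begin{center}
\begin{tabular}{lccc}\toprule
 Coordinate $i$ & $p$ & $\lambda$ & $\pi$\\\midrule
 $q_i\ne*$, $y_i=z_i$ & $(1-c)/2$ & $(1-c)^{4/3}/2$ & $1/2$\\
 $q_i\ne*$, $y_i\ne z_i$ & $(w-b)/2$ & $(w-b)^{4/3}/2$ & $1/2$\\
 $q_i=*$, $y_i=z_i$ & $c$ & $3c/2$ & $8c/27$\\
 $q_i=*$, $y_i\ne z_i$ & $b/2$ & $2b/3$ & $27b/128$\\\bottomrule
\end{tabular}
\end{center}
All entries are nonnegative, because $0\le b\le c\le1$, and every row satisfies $p^4=\lambda^3\pi$.
H\"older's inequality therefore gives
\begin{equation}\label{eq:holder}
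 M|\Phi(\rho)|\le\Lambda^{3/4}\,\Pi^{1/4},\qquad
 \Lambda=\sum\lambda_q(y,z),\qquad
 \Pi=\sum\pi_q(y,z)\,G_q(y,z)^4,
\end{equation}
where both sums have the same range as~\eqref{eq:expansion}.

To bound $\Lambda$, fix $y\ne z$ and sum over $q$.
There are two choices of a symbol $q_i$ if $y_i=z_i$ and one choice if $y_i\ne z_i$, in addition to the choice $q_i=*$.
For $u\ge-1$ we have $(1+u)^{4/3}\le(1+u)(1+u/3)$.
So a coordinate with $y_i=z_i$ contributes
\[
 (1-c)^{4/3}+\frac{3c}2\le U:=1+\frac c6+\frac{c^2}3.
\]
Since $w-b=1+(\xi-b)$ and $|\xi-b|\le c$, a coordinate with $y_i\ne z_i$ contributes
\[
 \frac{(w-b)^{4/3}}2+\frac{2b}3\le V:=\frac12\Bigl(1+\frac{4\xi}3+\frac{c^2}3\Bigr).
\]
The hypothesis $c\ge8\xi$ says that $U\ge2V$.
By Lemma~\ref{lem:pairs}(c),
\begin{equation}\label{eq:Lambda}
 \Lambda\le2(U+V)^n=2\Bigl(\frac32\Bigr)^n\Bigl(1+\frac c9+\frac{4\xi}9+\frac{c^2}3\Bigr)^n.
\end{equation}

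To bound $\Pi$, fix $q$ and sum over $y\ne z$.
Apply Proposition~\ref{prop:parity} with $\alpha=8c/27$ and $\beta=27b/128$, noting that $\alpha\ge\beta$ because $c\ge b$.
For these values,
\[
 X:=\frac{81\alpha+63\beta}{16}=\frac32\,c+\frac{1701}{2048}\,b\le\frac32\Bigl(c+\frac59\,b\Bigr).
\]
There are $\binom nm3^{n-m}$ partial masks with $m$ free coordinates, and each contributes at most $2^{-(n-m)}\cdot512X^m$.
Hence
\begin{equation}\label{eq:Pi}
 \Pi\le512\Bigl(\frac32+X\Bigr)^n\le512\Bigl(\frac32\Bigr)^n\Bigl(1+c+\frac59\,b\Bigr)^n.
\end{equation}

Insert~\eqref{eq:Lambda} and~\eqref{eq:Pi} into~\eqref{eq:holder}, and use $1+u\le e^u$ and $2^{3/4}512^{1/4}=8$.
This gives $|\Phi(\rho)|\le(8/\mu)e^{nE}$, where by~\eqref{eq:bc}
\[
 E=\frac34\Bigl(\frac c9+\frac{4\xi}9+\frac{c^2}3\Bigr)+\frac14\Bigl(c+\frac59\,b\Bigr)
 =\xi+\frac{17}{36}\,b+\frac{\xi^2}3+\frac{c^2}4.
\]
Finally, $\xi^2/3\le c^2/12$.
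\end{proof}

\section{Separating the levels}\label{sec:levels}

We test the sequences $\sigma_k$ and $\delta_k$ against a nonnegative function of the level $k$.
It must be close to one at $k=0$ and exponentially small against $\delta_k$.
Its difference from one must also be a combination of exponentials $\rho^k$ to which Proposition~\ref{prop:cross} applies.

\subsection{A polynomial that is flat at zero and at one}

The polynomial below is a classical binomial tail, familiar for example from the construction of wavelets \cite[Section~6.1]{Daubechies92}.

\begin{lemma}\label{lem:polynomial}
For every even $\ell\ge2$ there is a real polynomial $\psi(v)=1-\sum_{j=\ell}^{2\ell-1}\gamma_jv^j$ such that
\begin{align}
 \sum_{j=\ell}^{2\ell-1}|\gamma_j|u^j&\le\bigl(4u(1+u)\bigr)^\ell&&\text{for all }u\ge0,\label{eq:coefficients}\\
 0\le\psi(v)&\le0.82^\ell\,v^{-\ell/3}+(27/64)^\ell\,v^{5\ell}&&\text{for all }v>0.\label{eq:majorant}
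\end{align}
\end{lemma}
\begin{proof}
Put
\[
 Q(v)=\sum_{j=0}^{\ell-1}\binom{\ell-1+j}jv^j,\qquad\psi(v)=(1-v)^\ell Q(v).
\]
For $0\le v\le1$, toss a coin with probability $v$ of heads until one side has appeared $\ell$ times.
Then $\psi(v)$ is the probability that this side is tails.
Adding the probability of the other outcome gives the polynomial identity
\[
 (1-v)^\ell Q(v)+v^\ell Q(1-v)=1.
\]
In particular, $1-\psi(v)=v^\ell Q(1-v)$ has only terms of degrees $\ell,\ldots,2\ell-1$, and $Q(1/2)=2^{\ell-1}$.
Since $Q$ has nonnegative coefficients and degree $\ell-1$,
\[
 Q(v)\le(2v)^{\ell-1}Q(1/2)\le(4v)^\ell\qquad\text{for }v\ge1/2.
\]
The left side of~\eqref{eq:coefficients} is at most $u^\ell Q(1+u)$, so~\eqref{eq:coefficients} follows.

As $\ell$ is even, $\psi(v)\ge0$ for $v>0$.
For $0<v\le1/2$ we have $\psi(v)\le1$ and $v^{1/3}<0.82$, which gives~\eqref{eq:majorant} in this range.
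For $v\ge1/2$ we have $\psi(v)\le(4v|1-v|)^\ell$.
On $[1/2,1]$ the function $4v^{4/3}(1-v)$ is largest at $v=4/7$, where it equals $\frac{48}{49}(4/7)^{1/3}<0.82$.
On $[1,\infty)$ the function $4(v-1)/v^4$ is largest at $v=4/3$, where it equals $27/64$.
These two bounds give~\eqref{eq:majorant} in the remaining ranges.
\end{proof}

\subsection{The choice of parameters}

Suppose that $n=10^5\ell$ with $\ell\ge2$ even, and put
\begin{equation}\label{eq:parameters}
 \xi=\frac1{8000},\qquad Z=e^{\xi n},\qquad
 v_k=\exp\Bigl(150\Bigl(\frac kn-\frac14\Bigr)\Bigr)\quad(0\le k\le n).
\end{equation}
For real $j$ we have $v_k^j=e^{t(k-n/4)}$ with $t=150j/n$.
We also note that $n\xi=12.5\ell$ and $n\xi^2=\ell/640$.

\begin{lemma}[Moment estimates]\label{lem:moments}
With these parameters,
\begin{equation}\label{eq:diagonal-moments}
 \sum_k\delta_kv_k^{-\ell/3}\le2Z\cdot1.002^\ell,\qquad
 \sum_k\delta_kv_k^{5\ell}\le2Z\cdot1.8^\ell,
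\end{equation}
and
\begin{equation}\label{eq:cross-moments}
 \Bigl|\sum_k(\sigma_k-\delta_k)v_k^j\Bigr|\le\frac{8Z}\mu\cdot0.154^j
 \qquad\text{for }\ell\le j\le2\ell.
\end{equation}
\end{lemma}
\begin{proof}
We use the inequality $(1+e^t)/2=e^{t/2}\cosh(t/2)\le e^{t/2+t^2/8}$, valid for all real $t$.
Let $t\ge-4\xi$ and put $\theta=2\xi+t/2+t^2/8$.
Then $\theta\ge0$ and $w^2(1+e^t)/2\le e^\theta$.
Lemma~\ref{lem:spectrum}(c), with $\rho=e^t$ and $s=e^\theta$, gives
\[
 \sum_k\delta_ke^{t(k-n/4)}\le2\exp\Bigl(n\Bigl(\frac\theta2+\frac{\theta^2}8-\frac t4\Bigr)\Bigr)
 =2Z\exp\Bigl(n\Bigl(\frac{t^2}{16}+\frac{\theta^2}8\Bigr)\Bigr).
\]
The power $-\ell/3$ corresponds to $t=-4\xi$ and $\theta=2\xi^2$.
The last exponent is then $n(\xi^2+\xi^4/2)<0.0016\ell$, and $e^{0.0016}<1.002$.
The power $5\ell$ corresponds to $t=0.0075$ and $\theta<0.0041$.
The last exponent is then less than $(0.352+0.211)\ell$, and $e^{0.563}<1.8$.
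This proves~\eqref{eq:diagonal-moments}.

For $\ell\le j\le2\ell$, the number $t=150j/n$ satisfies $12\xi\le t\le0.003$.
Take $\rho=e^t$ in~\eqref{eq:bc}.
Since $1<w^2<1.0003$ and $t\le e^t-1\le1.0016t$, we have
\[
 6\xi\le t/2\le b\le0.501t,\qquad 8\xi\le c\le0.67t.
\]
So Proposition~\ref{prop:cross} applies, and
\[
 \frac{17}{36}\,b+\frac{c^2}3\le0.2366t+0.15t^2\le0.2375t=\frac t4-\frac t{80}.
\]
The left side of~\eqref{eq:cross-moments} equals $e^{-tn/4}|\Phi(e^t)|$, which is therefore at most
\[
 \frac{8Z}\mu\,e^{-tn/80}=\frac{8Z}\mu\,e^{-1.875j}.
\]
Since $e^{-1.875}<0.154$, this proves~\eqref{eq:cross-moments}.
\end{proof}

\subsection{From the spectrum to the code size}

\begin{proposition}\label{prop:density}
If $n=10^5\ell$ with $\ell\ge2$ even, then $\mu\le10\cdot0.91^\ell$.
\end{proposition}
\begin{proof}
We may assume that $\mu\ge0.91^\ell$.
Use the parameters~\eqref{eq:parameters} and the polynomial $\psi$ of Lemma~\ref{lem:polynomial}.

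We first bound the weight at level zero from below.
We have
\[
 (1+\xi/2)^{2n}\ge e^{n\xi-n\xi^2/4}\ge Z\cdot0.999^\ell.
\]
Since $Z=e^{12.5\ell}$, it follows that $\mu(1+\xi/2)^n\ge2$, and Lemma~\ref{lem:spectrum}(b) gives $\sigma_0\ge\frac14\mu^2Z\cdot0.999^\ell$.
Also $v_0=e^{-37.5}$, so $\psi(v_0)\ge1/2$ by~\eqref{eq:coefficients}.
All the numbers $\sigma_k$ and $\psi(v_k)$ are nonnegative, and hence
\begin{equation}\label{eq:lower}
 \sum_k\sigma_k\psi(v_k)\ge\frac18\,\mu^2Z\cdot0.999^\ell.
\end{equation}

We next bound the same sum from above.
By Lemma~\ref{lem:spectrum}(a), the constant term of $\psi$ contributes equally against $\sigma_k$ and against $\delta_k$.
So
\[
 \sum_k\sigma_k\psi(v_k)=\sum_k\delta_k\psi(v_k)-\sum_{j=\ell}^{2\ell-1}\gamma_j\sum_k(\sigma_k-\delta_k)v_k^j.
\]
By~\eqref{eq:majorant} and~\eqref{eq:diagonal-moments}, the first term is at most
\[
 2Z(0.82\cdot1.002)^\ell+2Z\Bigl(\frac{27}{64}\cdot1.8\Bigr)^\ell\le4Z\cdot0.822^\ell.
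\]
By~\eqref{eq:cross-moments} and~\eqref{eq:coefficients}, the second term has absolute value at most
\[
 \frac{8Z}\mu\,(4\cdot0.154\cdot1.154)^\ell\le8Z\Bigl(\frac{0.72}{0.91}\Bigr)^\ell\le8Z\cdot0.822^\ell.
\]
Comparing with~\eqref{eq:lower}, we conclude that
\[
 \mu^2\le96\Bigl(\frac{0.822}{0.999}\Bigr)^\ell\le100\cdot0.91^{2\ell}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that every trifferent code of any blocklength $n$ satisfies
\begin{equation}\label{eq:all-lengths}
 \mu\le13\cdot0.91^{n/10^5}.
\end{equation}
For $n<2\cdot10^5$ this follows from $\mu\le2$, which is Lemma~\ref{lem:restriction}(a) with all coordinates free.
Otherwise let $n'$ be the largest multiple of $2\cdot10^5$ not exceeding $n$.
Averaging over the partial masks with free set $[n']$, we find one with $|C_q|\ge(2/3)^{n-n'}M$.
If $|C_q|\ge3$, then $C_q$ projects injectively onto a trifferent code of blocklength $n'$, by Lemma~\ref{lem:restriction}(b).
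So $|C_q|\le T(n')$, and this also holds if $|C_q|\le2$.
Proposition~\ref{prop:density} now gives
\[
 \mu\le T(n')(2/3)^{n'}\le10\cdot0.91^{n'/10^5}\le\frac{10}{0.91^2}\cdot0.91^{n/10^5},
\]
which proves~\eqref{eq:all-lengths}.
By Bernoulli's inequality, $0.91^{1/10^5}\le1-9\cdot10^{-7}$.
Since $\frac32(1-9\cdot10^{-7})<1.499999$, the theorem follows.
\end{proof}

\begin{remark}[Why the weight $w$ is needed]
With $w=1$, Lemma~\ref{lem:pairs}(a) controls the codewords at distance more than $n/2$ from the anchor, but it allows substantial weight on codewords at smaller distances.
Their subcubes have Fourier weight at levels below $n/4$, where $\psi(v_k)$ need not be small.
Taking $w>1$ suppresses these codewords, and this is the source of the first estimate in~\eqref{eq:diagonal-moments}.
The numerical parameters were chosen to keep the arithmetic short and are not optimal.
\end{remark}

\section*{AI use disclosure}
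\addcontentsline{toc}{section}{AI use disclosure}
The arguments and the text of this paper were produced by an AI model.
No step of the proof relies on a computer calculation.

\begin{thebibliography}{99}

\bibitem{BK25}
Siddharth Bhandari and Abhishek Khetan.
\newblock Improved upper bound for the size of a trifferent code.
\newblock {\em Combinatorica}, 45:2, 2025.

\bibitem{BK26}
Siddharth Bhandari and Abhishek Khetan.
\newblock Constructions and upper bounds for trifferent codes.
\newblock arXiv:2611.33212, 2026.

\bibitem{BDGP24}
Anurag Bishnoi, Jozefien D'haeseleer, Dion Gijswijt, and Aditya Potukuchi.
\newblock Blocking sets, minimal codes and trifferent codes.
\newblock {\em Journal of the London Mathematical Society}, 109(6):e12938, 2024.

\bibitem{CRSS98}
A.~R. Calderbank, E.~M. Rains, P.~W. Shor, and N.~J.~A. Sloane.
\newblock Quantum error correction via codes over $\mathrm{GF}(4)$.
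\newblock {\em IEEE Transactions on Information Theory}, 44(4):1369--1387, 1998.

\bibitem{CD21}
Simone Costa and Marco Dalai.
\newblock A gap in the slice rank of $k$-tensors.
\newblock {\em Journal of Combinatorial Theory, Series A}, 177:105335, 2021.

\bibitem{Daubechies92}
Ingrid Daubechies.
\newblock {\em Ten Lectures on Wavelets}.
\newblock SIAM, Philadelphia, 1992.

\bibitem{DF26}
Stefano Della~Fiore.
\newblock A note on vector trifferent codes over the sphere.
\newblock arXiv:2608.04256, 2026.

\bibitem{DGP22}
Stefano Della~Fiore, Alessandro Gnutti, and Sven Polak.
\newblock The maximum cardinality of trifferent codes with lengths 5 and 6.
\newblock {\em Examples and Counterexamples}, 2:100051, 2022.

\bibitem{Delsarte73}
Philippe Delsarte.
\newblock An algebraic approach to the association schemes of coding theory.
\newblock {\em Philips Research Reports Supplements}, 10, 1973.

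\bibitem{Elias88}
Peter Elias.
\newblock Zero error capacity under list decoding.
\newblock {\em IEEE Transactions on Information Theory}, 34(5):1070--1074, 1988.

\bibitem{HSG26}
Xuejiao Han, Yubo Sun, and Gennian Ge.
\newblock Polynomially improved lower bounds for trifferent codes via locally sparse $3$-uniform hypergraphs.
\newblock arXiv:2607.26376, 2026.

\bibitem{KM88}
J\'anos K\"orner and Katalin Marton.
\newblock New bounds for perfect hashing via information theory.
\newblock {\em European Journal of Combinatorics}, 9(6):523--530, 1988.

\bibitem{Kurz24}
Sascha Kurz.
\newblock Trifferent codes with small lengths.
\newblock {\em Examples and Counterexamples}, 5:100139, 2024.

\bibitem{PZ22}
Cosmin Pohoata and Dmitriy Zakharov.
\newblock On the trifference problem for linear codes.
\newblock {\em IEEE Transactions on Information Theory}, 68(11):7096--7099, 2022.

\bibitem{Schrijver05}
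Alexander Schrijver.
\newblock New code upper bounds from the Terwilliger algebra and semidefinite programming.
\newblock {\em IEEE Transactions on Information Theory}, 51(8):2859--2866, 2005.

\bibitem{YZ26}
Chen Yuan and Ruiqi Zhu.
\newblock Improving the trifference lower bound via non-perfect hashing.
\newblock arXiv:2611.11262, 2026.

\end{thebibliography}
\end{document}
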